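\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\an}[1]{\langle#1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Quasi-Polynomial Computation of Two-Dimensional Entropy for All Symmetric Isotropic Nearest Neighbor Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be the entropy, or pressure, of the nearest neighbor model on $\Z^2$ defined by an arbitrary symmetric nonnegative matrix. We prove that the transfer matrix bounds of circumference $m$ converge to $h$ at the rate $(\log m)^{O(1)}/m^2$, which is optimal up to the logarithmic factor. We deduce that $h$ can be computed deterministically within $\epsilon$ in time $\exp((\log 1/\epsilon)^{O(1)})$. The previous general bound was $\exp(O(1/\epsilon))$. No decay of correlations is assumed, and the bounds are uniform through all phase transitions.
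\end{abstract}

\section{Introduction}

The basic numerical invariant of a lattice model is the exponential growth rate $h$ of its weighted number of configurations. Depending on the field, it is called the entropy, the pressure or the capacity. On $\Z^2$ it is seldom known in closed form, and for general nearest neighbor constraints it is not computable \cite{HM}. Symmetric constraints are an exception. Friedland \cite{Fr} proved that their entropy is computable, and Friedland and Peled \cite{FP} gave a systematic theory of converging upper and lower bounds, of the kind used for hard squares in \cite{CW}. See \cite{Bui} for a recent combinatorial treatment. This paper concerns how fast these bounds converge and how fast $h$ can be computed.

Write $\an{q}:=\{1,\ldots,q\}$, and let $\Delta\ne0$ be a symmetric nonnegative $q\times q$ matrix. Put
\begin{equation}\label{defh}
h=h(\Delta):=\lim_{n\to\infty}\frac1{n^2}\log\sum_{\sigma:\an{n}^2\to\an{q}}\ \prod_{ij}\Delta_{\sigma_i\sigma_j},
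\end{equation}
where the product is over the edges of the box $\an{n}^2$. For a $0$-$1$ matrix this is the entropy of a symmetric isotropic nearest neighbor digraph in the sense of \cite{FP}; the corresponding subshift is now called a Hom shift. Vertex weights can be absorbed into $\Delta$. Hence the class includes proper colorings, the hard-core and Widom--Rowlinson models at all activities, and the Ising, Potts and clock models at all temperatures and fields.

Let $\theta(m)$ be the spectral radius of the row-to-row transfer matrix with period $m$. For even $m$ the bounds of \cite[Corollary 3.2]{FP} include
\begin{equation}\label{FP}
\frac{\log\theta(m+2)-\log\theta(m)}2\le h\le\frac{\log\theta(m)}m .
\end{equation}
They differ by $O(1/m)$ and take time $q^{O(m)}$ to evaluate, so they give $h$ within $\epsilon$ in time $\exp(O(1/\epsilon))$. We know of no better earlier bound for the whole class.

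Polynomial time algorithms are known when correlations decay exponentially in a suitable sense. This was shown for hard squares by Gamarnik and Katz \cite{GK} and Pavlov \cite{Pa}, and more generally by Marcus and Pavlov \cite{MP}. Adams, Brice\~no, Marcus and Pavlov \cite{ABMP} reached parts of the nonuniqueness region. They treat the ferromagnetic Potts model off its critical point, and the hard-core and Widom--Rowlinson models at small and at large activities. These methods do not apply at critical points, nor where the phase diagram is not understood.

Our results require no information about the phase diagram. There is an absolute constant $\gamma$, and for each $q$ a constant $C$, such that the following hold for \emph{every} $\Delta$ of order $q$.
\begin{enumerate}
\item[(A)] Both bounds in (\ref{FP}) are within $C(\log m)^\gamma/m^2$ of $h$ (Theorem \ref{rate}).
\item[(B)] A deterministic algorithm computes $h$ within $\epsilon$ in time $\exp\bigl(C(\log 1/\epsilon)^{\gamma+3}\bigr)$ (Theorem \ref{alg}).
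\end{enumerate}
The power $m^{-2}$ in (A) is optimal, since $\log\theta(m)-mh\sim\pi/(12m)$ for the critical Ising model \cite{BCN}. Isotropy cannot be dropped: if the only constraint is that each row be constant, then $\log\theta(m)-mh=\log q$ for all $m$.

The algorithm in (B) is a form of the higher-order tensor renormalization group of Xie et al.\ \cite{Xie}. It belongs to a family of heuristic truncation methods that includes \cite{LN} and goes back to Baxter's monomer-dimer computation \cite{Bax}. What is new in (B) is the proof that it converges, at this rate, for all the models. Our constants are large, and we do not obtain polynomial time or any result in higher dimensions.

We now describe the proof. Call $a(m):=\log\theta(m)-mh$ the \emph{excess}. Conformal field theory predicts $a(m)\sim\pi c/(6m)$, where $c$ is the central charge \cite{BCN}, and Zamolodchikov's $c$-theorem \cite{Zam} says that $c$ decreases as the scale grows. We prove a rough lattice version of this: the quantity $1+ma(m)$, maximized over the axis and diagonal directions, grows by at most a constant factor from the scale $m^{499/500}$ to the scale $m$.

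To do so we regard the period as a vector and rotate it through a complex angle. The model is reflection positive \cite{FILS} both in the axes and in the diagonals. This gives analyticity in each coordinate separately, in two coordinate systems, and a cross theorem turns it into analyticity in the angle. When the imaginary part of the angle is $\log K$, the excess at scale $m/K$ supplies a bound. The maximum principle carries this bound back to real angles.

Analytic continuation in a rotation angle is a classical device of quantum field theory; compare Borchers' theorem and Florig's proof of it \cite{Bor,Flo}. Qiu \cite{Qiu} recently used two families of lattice mirrors and an entire function of the angle to study the rotational invariance of two-point functions. The difficulty in our setting is that an oblique torus has no usable transfer matrix. We avoid it by attaching the cylinder as a handle to an octagon, and gluing the result to its own mirror image.

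The paper is organized as follows. In Section 2 we define norms of surfaces and bound them by the excess. In Section 3 we show by an entropy argument that the excess tends to zero. In Section 4 we prove a cross theorem for functions on a lattice. In Section 5 we study the octagon with a handle. In Section 6 we prove the main inequality and (A), and in Section 7 we prove (B).

\section{Surfaces and Their Norms}

Multiplying $\Delta$ by a constant only shifts $h$, so we assume $h=0$ unless stated otherwise. A chessboard coloring shows that all entries of $\Delta$ are then at most $1$. The letter $C$ denotes constants that depend only on $q$, while $C_0,C_1,\ldots$ are absolute. For matrices, $\|\cdot\|_2$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\rm op}$ is the operator norm.

A \emph{frame} is the standard basis of $\R^2$ rotated through a multiple of $\pi/4$. Its \emph{mesh} is $d=2$ if it is parallel to the axes, and $d=\sqrt2$ if it is diagonal. Let $\cL$ be the set of grid points whose standard coordinates are both even. In the coordinates $(x,y)$ of any frame, $d\Z^2$ consists of grid points and
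\[2d\Z^2\subseteq\cL\subseteq d\Z^2 .\]
Moreover the lines $x\in\frac d2\Z$, $y\in\frac d2\Z$ and $x=y$ are mirrors of the grid.

A \emph{cell} is half of a unit square, that is, a right triangle whose legs are grid edges. A \emph{surface} $P$ is a finite union of cells glued along sides of equal length. The weight $\wt(\sigma)$ of a coloring of its vertices is the product of $\Delta_{\sigma_i\sigma_j}^{1/2}$ over all cells and both of their legs $ij$. It does not depend on which diagonal divides a unit square. For a coloring $\tau$ of $\partial P$, let $Z_P(\tau)$ be the total weight of its extensions, and put
\[\|P\|:=\Bigl(\sum_\tau Z_P(\tau)^2\Bigr)^{1/2}.\]
Thus $\|P\|^2$ is the total weight of the \emph{double} of $P$, which consists of two copies of $P$ glued along $\partial P$.

Let $F_1,\ldots,F_k$ be functions of finitely many color variables, each variable occurring in at least two of them. Summing out one variable at a time with H\"older's inequality gives
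\begin{equation}\label{CS}
\sum|F_1\cdots F_k|\le\|F_1\|_2\cdots\|F_k\|_2 .
\end{equation}
Forcing some variables to be equal only decreases the left side. In particular $\|P\|\le\prod\|P_i\|$ when $P$ is cut into pieces $P_i$.

Fix a frame, and let $R(X,t)$ be the rectangle with sides $X,t\in d\N$. A large rectangle or torus can be almost filled with large boxes. Since $h=0$, its total weight is therefore at most $e^{o(\text{area})}$. Conversely, almost filling a large box with translates of $R(X,t)$ and using (\ref{CS}) shows that
\begin{equation}\label{geone}
\|R(X,t)\|\ge1 .
\end{equation}

For $m\in d\N$, let $T_m$ be the function $Z_P$ of the cylinder of circumference $m$ and height $d$, viewed as a matrix indexed by the colorings of its two boundary circles. The middle circle is a mirror, so $T_m$ has the form $MM^\top$ and is positive semidefinite. Put
\[T_m(z):=T_m^{z/d}\quad(\Re z>0),\qquad T_m(0):=I,\qquad a(m):=\frac1d\log\|T_m\|_{\rm op}.\]
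In an axis frame $a(m)=\log\theta(m)$ is the excess defined above.

\begin{lemma}\label{basic}
In each frame $a(m)$ is convex and nonincreasing, and $0\le a(m)\le\log q$.
\end{lemma}

\begin{proof}
The $m\times X$ torus has total weight $\tr T_m(X)=\tr T_X(m)$. Hence
\[a(m)=\lim_{X\to\infty}X^{-1}\log\tr T_X(m),\]
which is convex in $m$. We have $\tr T_X(0)\le q^X$, $\tr T_X(m+d)\le e^{da(X)}\tr T_X(m)$ and $\limsup a(X)/X\le0$. So $a(m+d)\le a(m)\le\log q$.

The double of $R(X,t)$ is a cylinder with both ends folded shut. Therefore
\begin{equation}\label{pillow}
\|R(X,t)\|^2=\an{b,T_{2t}(X)b},
\end{equation}
where $b$ is the indicator of the colorings invariant under the fold. Letting $X\to\infty$ and using (\ref{geone}) gives $a(2t)\ge0$. By monotonicity $a\ge0$.
\end{proof}

Define
\[\alpha(t):=\frac1{1+t}+\max_{\rm frames}a\bigl(d\lceil t/d\rceil\bigr),\qquad
\beta_0(n):=1+\int_0^n\alpha(t)\,dt,\qquad
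\beta(n):=\sum_{1\le2^j\le n}\beta_0(n/2^j).\]
The function $\alpha$ is nonincreasing and $\beta_0$ is concave. It follows that for $n,K\ge1$ and $0<t\le n$
\begin{equation}\label{beta}
\beta(n)\ge\log n,\qquad\beta(n)\ge t\alpha(t),\qquad\beta(Kn)\le4K\beta(n).
\end{equation}
A \emph{dyadic triangle} is a right isosceles triangle with legs of length $2^kd$, $k\ge0$, along the axes of a frame.

\begin{lemma}\label{norms}
Let $X\ge t$ belong to $d\N$. Then
\begin{enumerate}
\item[(a)] $\log\|R(X,t)\|\le C\beta_0(t)+X\alpha(t)$;
\item[(b)] $\log\|T_{2X}(z)\|_2\le C\beta_0(t)+(2X+\Re z)\alpha(t)$ whenever $\Re z\ge t$;
\item[(c)] a dyadic triangle $P$ with legs $t$ satisfies $\log\|P\|\le C\beta(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{pillow}), attaching a $d\times s$ strip to a side of length $s$ multiplies the squared norm of a rectangle by at most $e^{da(2s)}$. Grow a $d\times d$ square to a $t\times t$ square, alternating the two directions, and then lengthen it to $X$. This proves (a). For (b), cutting a cylinder into two rectangles gives $\|T_{2X}(t)\|_2\le\|R(X,t)\|^2$, and the remaining power of $T_{2X}$ has operator norm at most $e^{\alpha(t)\Re z}$.

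For (c), suppose first that a right isosceles triangle is attached to a surface $P'$ along both of its legs. For fixed colors at the two acute vertices, this applies a matrix $M$ to $Z_{P'}$. The entries of $M^\top M$ are values of $Z_Q$, where $Q$ is the square formed by two such triangles. So the norm is multiplied by at most $\|Q\|^{1/2}$.

Now place a square of side $t/2$ in the right angle of $P$, followed along each leg by squares of sides $t/4,t/8,\ldots,d$. What remains consists of two tips of bounded size and, for each of the smaller squares, one triangle of the same size attached along both legs. Summing the bounds (a) proves (c).
\end{proof}

\section{The Excess Tends to Zero}

Consider a random coloring of a surface $P$ that almost surely has positive weight. Write $H(X)$ for the Shannon entropy of the colors on a set $X$, and put
\[S(P):=H(P)+\mathbb E\log\wt .\]
This is at most the logarithm of the total weight, with equality for the Gibbs distribution. If $Y$ cuts $P$ into $P_1$ and $P_2$, then
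\begin{equation}\label{submod}
S(P)\le S(P_1)+S(P_2)-H(Y),
\end{equation}
with equality when the parts are independent given $Y$. To \emph{reflect} a random coloring across a side $Y$ means to attach a mirror copy that is conditionally independent given the colors on $Y$. Such gluings are familiar from work on Sidorenko's conjecture, see \cite{CL}. The next lemma is an entropy form of the chessboard estimate.

\begin{lemma}\label{nogain}
Every random coloring of a rectangle $R$, in any frame, satisfies $S(R)\le\frac12\sum_XH(X)$, where $X$ runs over the four sides.
\end{lemma}

\begin{proof}
By successive reflections form a row of $2k$ copies of $R$, and then a stack of $2k$ such rows. By the equality case of (\ref{submod}) and subadditivity of entropy along the long sides, the stack has $S\ge4k^2\bigl(S(R)-\frac12\sum H(X)\bigr)$. Its total weight is at most $e^{o(k^2)}$.
\end{proof}

\begin{prop}\label{zero}
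We have $\alpha(t)\to0$, and hence $\beta(t)/t\to0$, as $t\to\infty$, uniformly over all $\Delta$ of order $q$.
\end{prop}

\begin{proof}
Fix $\Delta$ and a frame, and let $a_\infty:=\lim a(m)$. We show that $a_\infty=0$.

\emph{Step 1: a Gibbs measure.} Take the Gibbs distributions on the tori of width $m=j!\,d$ and height $X=jm$, and let $\nu$ be a subsequential local limit as $j\to\infty$. It is a translation invariant Gibbs measure. For a Gibbs measure put
\[s(P):=\mathbb E\log Z_P=S(P)-H(\partial P).\]
If $Y$ cuts $P$ into $P_1$ and $P_2$, then
\begin{equation}\label{sadd}
s(P)=s(P_1)+s(P_2)+H(Y\mid\partial P).
\end{equation}

Each torus has $S\ge Xa_\infty\ge0$. Cutting it into equal squares and passing to the limit shows that these squares have $S\ge0$ under $\nu$. So the limit of $S$ per unit area is zero for $\nu$. Thus $S(R)$ and $s(R)$ are $o(\text{area})$ for large rectangles $R$ in every frame.

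Next remove from the torus a vertical strip of width $t$. By Lemma \ref{nogain} the rest has $S\le H(\text{vertical circle})+Cm$. Cut the circle and the strip into pieces of height $N$, and use (\ref{sadd}) for the strip. In the limit we obtain, under $\nu$,
\begin{equation}\label{ainf}
Na_\infty\le H(\text{vertical segment of length }N)+s(R(t,N))+Ct .
\end{equation}

\emph{Step 2: entropy rates.} From now on we work with $\nu$. For each of the four mirror directions $e$, let $h_e$ be the entropy per unit length of a line of that direction. Let $u_e(t):=-\lim_N s(R)/N$, where $R$ has length $N$ along $e$ and width $t$. The limit exists by (\ref{sadd}). For a segment $X$ of direction $e$ and length $|X|$, write $h_X:=h_e|X|$.

For a convex polygon with sides $X$ put $\Phi(P):=S(P)-\frac12\sum_Xh_X$. By (\ref{submod}) and $H(Y)\ge h_Y$, the function $\Phi$ is subadditive under straight cuts. Hence $k^2\Phi(R)\ge\Phi(kR)=o(k^2)$, and so $\Phi(R)\ge0$ for every rectangle. Together with Lemma \ref{nogain} this gives $S(R)/N\to h_e$ for the rectangles that define $u_e(t)$. If $X,X'$ are their long sides, it follows that
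\begin{equation}\label{oneside}
H(X\mid X')=u_e(t)N+o(N).
\end{equation}
Thus $0\le u_e(t)\le h_e$. By (\ref{sadd}) and (\ref{oneside}), $-u_e(t+t')\le-u_e(t)-u_e(t')+u_e(t')$. So $u_e(t)$ increases to a limit $u_e$, and we write $u_X:=u_e|X|$. If $X$ is the midline of a rectangle $R$ of length $N$ and width $2t$, then (\ref{sadd}) also gives
\begin{equation}\label{twoside}
H(X\mid\partial R)=\bigl(2u_e(t)-u_e(2t)\bigr)N+o(N).
\end{equation}
By (\ref{ainf}), $a_\infty\le h_e-u_e$ for the vertical direction $e$. It suffices to prove $h_e=u_e$ for all $e$.

Every straight cut $Y$ of a convex polygon $P$ satisfies $H(Y\mid\partial P)\le u_Y$. Indeed, conditioning on $\partial P$ is the same as conditioning on everything outside the interior of $P$. This includes a half-line continuing $Y$ and a whole line parallel to $Y$, at some distance $t$. The chain rule then bounds $H(Y\mid\partial P)$ by $|Y|$ times the conditional entropy rate $u_e(t)$.

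By (\ref{sadd}), the function $\Psi(P):=s(P)+\frac12\sum_Xu_X$ is therefore subadditive too, and so it is nonnegative on rectangles. Let $P,P'$ be the two halves of an axis square of side $N$, cut along either diagonal. We conclude that
\begin{equation}\label{halves}
\Phi(P)+\Phi(P')\ge0,\qquad\Psi(P)+\Psi(P')\ge0 .
\end{equation}

\emph{Step 3: conditioning.} Let $X,Y,Z$ be the sides of $P$, in any order. Translate each side outward along its normal by $j$ meshes of its frame, obtaining $X',Y',Z'$. Let $X^*$ be the union of these three segments. Write $A\lesssim B$ if $\limsup_j\limsup_N(A-B)/N\le0$, and $A\approx B$ if also $B\lesssim A$. Put
\[U:=u_X+u_Y+u_Z,\qquad c_X:=h_X-u_X\ge0,\qquad c:=c_X+c_Y+c_Z .\]
Then
\begin{equation}\label{cond}
H(X\mid X^*)\le H(X\mid X')\approx u_X,\qquad H(\partial P\mid X^*)\approx U,\qquad H(\partial P\mid X')\gtrsim H(\partial P)-c_X .
\end{equation}
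The first relation, and the upper bound in the second, follow from (\ref{oneside}). For the lower bound, trim about $10j$ from both ends of each side, and apply (\ref{twoside}) to the rectangles of half-width $j$ meshes that have the trimmed sides as midlines. Their interiors are disjoint from each other and from $X^*$. In the same way $H(X'\mid\partial P)\gtrsim u_X$, which gives the third relation.

\emph{Step 4: reflection around a vertex.} Reflected copies of $P$ around the vertex opposite to $X$ form a square $Q$. The number of copies is $k=4$ if $X$ is the hypotenuse and $k=8$ otherwise, and $\partial Q$ consists of $k$ copies of $X$. Conditionally on the colors on $X^*$, construct a random coloring of $Q$ from that of $P$ by two or three successive reflections. By the equality case of (\ref{submod}),
\[S(Q\mid X^*)\ge kS(P\mid X^*)-\tfrac k2\bigl(H(Y\mid X^*)+H(Z\mid X^*)\bigr)\gtrsim k\bigl(s(P)+U\bigr)-\tfrac k2(u_Y+u_Z).\]
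Now condition only on $X'$. This adds to $S$ the mutual information of $Q$ and $X^*$ given $X'$, which is at least $H(\partial P\mid X')-H(\partial P\mid X^*)$. On the other hand, Lemma \ref{nogain} gives $S(Q\mid X')\le\frac k2H(X\mid X')$. Using (\ref{cond}) we obtain
\[k\Psi(P)+H(\partial P)-c_X-U\lesssim0 .\]
Since $H(\partial P)=S(P)-s(P)=\Phi(P)-\Psi(P)+U+c/2$, this reads
\[(k-1)\Psi(P)+\Phi(P)+c/2-c_X\lesssim0 .\]
Add the same inequality for $P'$ and use (\ref{halves}), to get $c/2\lesssim c_X$. Summing over the three choices of $X$ gives $c\lesssim0$. Hence $h_e=u_e$ for all $e$, and $a_\infty=0$.

\emph{Step 5: uniformity.} Without the normalization $h=0$ we have $a(m)=d^{-1}\log\|T_m\|_{\rm op}-mh$. Consider the compact set of matrices with largest entry $1$. By Lemma \ref{basic}, $h$ is a uniform limit of continuous functions on this set. So the functions $a(m)$ are continuous and decrease to $0$. By Dini's theorem they converge uniformly.
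\end{proof}

\section{A Discrete Cross Theorem}

We use the Abel--Plana formula in the following finite form. Let $p<p'$ belong to $\frac12+\Z$, let $Y\ge1$, and let $F$ be holomorphic on the rectangle $[p,p']+i[-Y,Y]$. Then
\begin{equation}\label{AP}
\sum_{p<j<p'}F(j)=\int_p^{p'}F(z)\,dz+\Theta F(p)-\Theta F(p')+O\bigl((p'-p)e^{-2\pi Y}\max|F|\bigr),
\end{equation}
where
\[\Theta F(p):=-i\int_0^Y\frac{F(p+it)-F(p-it)}{e^{2\pi t}+1}\,dt .\]
It follows by integrating $F(z)\cot\pi z$ around the rectangle.

Suppose that a function on the positive quadrant extends to the right half-plane, with a uniform bound, in each variable separately. The classical cross theorem \cite{JP} says that it extends to the domain $|\arg x|+|\arg y|<\pi/2$. We need a version for functions that are given only at finitely many integer points.

Let $n,J,B\ge1$, let $\Xi$ exceed a large absolute constant, and assume
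\begin{equation}\label{crosspar}
2\log(nJ)\le\Xi\le n/J,\qquad B\sqrt J\ge20\,\Xi .
\end{equation}
Put $I:=\Z\cap[n/J,nJ]$ and
\[\omega(z):=\exp\bigl(-B(z/n)^{1/2}-B(n/z)^{1/2}\bigr).\]
Call a function on $I$ \emph{tame} if it differs by at most $e^{-4\Xi}$ from a function that is continuous and bounded by $1$ on the half-disc $\{\Re z\ge0,\ |z|\le2nJ\}$ and holomorphic in its interior.

\begin{lemma}\label{cross}
There are functions $k_j$, $j\in I$, holomorphic in the right half-plane, with the following property. If all rows and columns of $u:I\times I\to\C$ are tame, then $\tilde u(x,y):=\sum_{j,l}k_j(x)k_l(y)u(j,l)$ satisfies
\begin{align*}
|\omega(x)\omega(y)\,\tilde u(x,y)|&\le\Xi^4&&\text{if }|\arg x|+|\arg y|<\pi/2,\\
|\omega(x)\omega(y)\,(\tilde u-u)(x,y)|&\le e^{-\Xi}&&\text{if }x,y\in\Z\cap[10n/J,\,nJ/10].
\end{align*}
\end{lemma}

\begin{proof}
Define $k_j$ by
\[\omega(x)k_j(x)=\frac{\omega(j)}{2\pi j}\int_{-\Xi}^{\Xi}(x/j)^{i\xi}\,d\xi .\]
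First let $u$ be a tame function of one variable, and let $u_0$ be its holomorphic approximation. Let $p,p'$ be the half-integers adjacent to $I$. In the right half-plane $|\omega|\le1$, and $|\omega(z)|\le e^{-10\Xi}$ if $|z|\le2n/J$ or $|z|\ge nJ/2$. Hence (\ref{AP}) with $Y=\Xi$ gives, for real $|\xi|\le\Xi$,
\begin{equation}\label{mellin}
\hat u(\xi):=\sum_{j\in I}u(j)\omega(j)j^{-1-i\xi}=\int_p^{p'}u_0(z)\omega(z)z^{-1-i\xi}\,dz+O(e^{-3\Xi}).
\end{equation}
We may move the path to either half of the imaginary axis, using two circular arcs on which $\omega$ is negligible. Since $|z^{-i\xi}|=e^{\xi\arg z}$ and $\int_0^\infty|\omega(\pm it)|\,dt/t=O(1)$, we obtain
\begin{equation}\label{decay}
\hat u(\xi)=O(e^{-\pi|\xi|/2}).
\end{equation}

Now let $x\in[10n/J,nJ/10]$ be an integer. By (\ref{mellin}),
\[\omega(x)\sum_jk_j(x)u(j)=\int_p^{p'}u_0(z)\omega(z)\,\frac{(x/z)^{i\Xi}-(x/z)^{-i\Xi}}{2\pi i\log(x/z)}\,\frac{dz}z+O(e^{-2\Xi}).\]
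Let the path pass below $x$. Move it to the negative imaginary axis for the first term of the numerator, and to the positive imaginary axis for the second. The pole at $z=x$ is crossed once, and we get
\begin{equation}\label{invert}
\omega(x)\sum_jk_j(x)u(j)=\omega(x)u(x)+O(e^{-\pi\Xi/2}).
\end{equation}

In two variables, apply (\ref{decay}) in either variable, and use $\sum_{j\in I}1/j\le\Xi$ in the other. The double transform is then $O\bigl(\Xi\, e^{-\frac\pi2\max(|\xi_1|,|\xi_2|)}\bigr)$. In the stated domain $|x^{i\xi_1}y^{i\xi_2}|\le e^{\frac\pi2\max(|\xi_1|,|\xi_2|)}$, and the first claim follows. For the second, apply (\ref{invert}) in one variable after the other, using $\sum_j|\omega(x)k_j(x)|\le\Xi^2$ for real $x>0$.
\end{proof}

\section{An Octagon with a Handle}

Let $N$ be a power of $2$, let $10\le\ell\le N/100$, and put
\[E:=\beta(N)+N\alpha(\ell).\]
Let $O$ be the octagon given in standard coordinates by $|x|,|y|\le3N$ and $|x|+|y|\le4N$. In every frame $O$ is a square $[-W,W]^2$ with four dyadic triangles removed, and its horizontal and vertical sides have length $2Y$. Here $(W,Y)$ equals $(3N,N)$ or $(2\sqrt2N,\sqrt2N)$. The \emph{caps} $O_-:=O\cap\{y\le0\}$ and $O_+:=O\cap\{y\ge Y\}$ are unions of boundedly many dyadic triangles with legs $N$. Hence $\log\|O_\pm\|\le CE$.

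Let $v,w\in\cL$ satisfy $|v|\le N/2$ and $A:=\det(w,v)>0$. The strip between the lines $\R v$ and $w+\R v$, taken modulo $\Z v$, is a cylinder of area $A$. Slit $O$ along the segment $[0,v]$. For $0\le t\le1$, glue the point $tv$ of the left lip to the point $tv$ of the cylinder, and the point $tv$ of the right lip to $w+tv$. This operation is known as bubbling a handle \cite{KZ}.

All the gluings are integer translations, so the result $O(v,w)$ inherits the grid. It is a surface with boundary $\partial O$ and one singular vertex, at which $0$, $v$ and $w$ are identified. It depends on $w$ only modulo $\Z v$. Put
\[f(v,w):=\|O(v,w)\|^2 .\]
This number is defined without reference to a frame. We now express it by transfer matrices in every frame.

Fix a frame in which $v=(x,y)$ with $x\ge0$ and $y>0$. Choose the representative $w=(L,b)$ with $0\le b<y$. Then $A=Ly-bx$, and so $L>0$. Follow the horizontal line that leaves the left side of $O$ at height $s\in(0,y)$. If $s>b$, it reaches the right side at height $s-b$ after a length $2W+L$. If $s<b$, it arrives at height $s-b+y$ after a length $2W+L-x$. Thus $O(v,w)$ consists of the two caps and three rectangles:
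\begin{center}
\begin{tabular}{c|c|c|c|c}
&length&height&left part of bottom&right part of bottom\\\hline
$R_1$&$2W+L-x$&$b_1=b$&on $O_-$, length $W$&on $R_2$, length $W+L-x$\\
$R_2$&$2W+L$&$b_2=y-b$&on $R_1$, length $W+L$&on $O_-$, length $W$\\
$R_3$&$2W$&$b_3=Y-y$&on $R_2$, length $W+x$&on $R_1$, length $W-x$
\end{tabular}
\end{center}
The singular vertex divides each bottom into a left and a right part. A left part is glued to the left part of the top of the indicated piece, and a right part to the right part. The top of $R_3$ is glued to $O_+$.

Two features of this decomposition matter. The gluing pattern does not depend on the heights. Also, both vertical ends of each $R_i$ lie on $\partial O$, so in the double $R_i$ closes up into a cylinder, whose circumference $m_i$ is twice its length. Consequently
\begin{equation}\label{tri}
f(v,w)=f_{x,L}(b,\,y-b,\,Y-y),
\end{equation}
where $f_{x,L}(b_1,b_2,b_3)$ is a trilinear function of the matrices $T_{m_i}(b_i)$ whose coefficients do not depend on the $b_i$. This defines $f_{x,L}$ for complex heights, and it is holomorphic in each $b_i$ for $\Re b_i>0$.

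\begin{lemma}\label{upper}
Let $x,L\in d\Z$, $0\le x\le N/2$ and $L>0$. Suppose that $3\ell\le\Re b_i\le2N$ for $i=1,2,3$, except that one of $b_1,b_2$ may instead belong to $d\Z\cap[0,4\ell]$. Then
\[\log|f_{x,L}(b_1,b_2,b_3)|\le4L\alpha(\ell)+CE .\]
\end{lemma}

\begin{proof}
Let $t:=d\lceil\ell/d\rceil$. If there is no exception, apply (\ref{CS}) to the three matrices and the four copies of the caps, and use Lemma \ref{norms}(b).

Suppose that $b_1$ is exceptional. Write $T_{m_i}(b_i)=T_{m_i}(t)\,T_{m_i}(b_i-t)$ for $i=2,3$. This splits off slabs of height $t$ from the bottoms of $R_2$ and $R_3$. Cut these slabs and $R_1$ vertically at the singular vertex, in the case of $R_1$ at its position on the top side. Merge each part of $R_1$ with the part of a slab lying on it. We obtain four ordinary rectangles of total length $4W+L$, with heights $t$ or $t+b_1$. Each occurs twice in the double. Apply (\ref{CS}) to these rectangles, the caps and the two remaining matrices, and use Lemma \ref{norms}(a),(b). If $b_2$ is exceptional, take the slabs from $R_1$ and $R_3$ instead.
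\end{proof}

The next lemma shows that the handle detects the whole excess.

\begin{lemma}\label{lower}
In some frame let $v=(0,n)$ and $w=(L,0)$, where $n\in4d\N$, $L\in2d\N$ and $10\ell\le n\le N/10$. Then
\[\log f(v,w)\ge2La(n)-C(N/n)E .\]
\end{lemma}

\begin{proof}
Let $\phi$ be a nonnegative unit eigenvector of $T_n$ for its largest eigenvalue, chosen invariant under reversal of the circle. Regard $\phi$ as a function of the colorings of a segment of length $n$, equal to zero unless the two end colors agree. To \emph{put $\phi$ on} a segment means to multiply the weight by this function and to sum over those vertices of the segment that are not on the remaining boundary. Let $O_\phi$ be the slit octagon with $\phi$ on both lips.

Cut the double of $O(v,w)$ along the mirror $x=0$ of the octagon. Let $\tau$ be a coloring of this cut outside the two open slits. Let $F_\tau$ be the total weight of the doubled left half of $O$, as a function of the colorings of its two lips. Then
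\begin{equation}\label{mirror}
f(v,w)=\sum_\tau\an{F_\tau,(T_n(L)\otimes T_n(L))F_\tau}\ge e^{2La(n)}\sum_\tau\an{F_\tau,\phi\otimes\phi}^2=e^{2La(n)}\|O_\phi\|^2 .
\end{equation}
It remains to bound $\|O_\phi\|$ from below.

Take the band $[-W,W]\times[0,n]$, slit it along $x=0$, and put $\phi$ on both lips and on both vertical ends. Let $M$ be the resulting matrix, with rows indexed by the colorings of the bottom and columns by those of the top. It is symmetric. Let $\phi_s$ be the restriction of $\phi$ to the colorings with end color $s$. Since $\sum_s\an{\phi,T_n(W)\phi_s}=e^{Wa(n)}\ge1$, we have
\[\tr M=\sum_{s\in\an q}\an{\phi,T_n(W)\phi_s}^2\ge1/q .\]

Divide the slit band into layers $P_1,P_2,P_3$ of heights $n/4,n/2,n/4$. Each has norm at most $e^{CE}$. View $Z_{P_1}$ as a matrix $M_1$ with rows indexed by its bottom and columns by its other sides, the entry being zero if these disagree at a common vertex. Let $\Pi$ project onto its $D$ leading left singular vectors. Then $\|(I-\Pi)M_1\|_{\rm op}\le\|P_1\|/\sqrt D$.

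To estimate $\tr(I-\Pi)M$, first contract the top of $P_3$ with the row index of $(I-\Pi)M_1$. The result has Hilbert--Schmidt norm at most $\|P_3\|\,\|P_1\|/\sqrt D$. Then apply (\ref{CS}) to this result, $P_2$ and the four copies of $\phi$. We obtain
\[1/q\le\tr M\le D\|M\|_{\rm op}+e^{CE}/\sqrt D .\]
Choosing $D=\lceil4q^2e^{2CE}\rceil$ gives $\|M\|_{\rm op}\ge e^{-CE}$, with a new $C$.

Now stack $k=2\lceil W/n\rceil+3$ copies of the band, with the original one in the middle. The stack has norm $\|M^k\|_2\ge e^{-CkE}$. By the Cauchy--Schwarz inequality, its norm does not decrease when we remove the functions $\phi$ from its two vertical sides. Nor does it decrease when we close all the slits except the middle one. This follows by writing the squared norm as a sum of squares, as in (\ref{mirror}), and applying Cauchy--Schwarz to each term. What is left is the union of $O_\phi$, four dyadic triangles, and two rectangles with heights between $n$ and $3n$. Hence $\|O_\phi\|\ge e^{-CkE}$.
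\end{proof}

\section{Main Inequality and the Rate of Convergence}

\begin{prop}\label{main}
There are an absolute constant $C_0$ and a constant $K_0=K_0(q)$ with the following property. Fix a frame, and let $K\ge K_0$ and $n\in4d\N$ satisfy $K^{200}\beta(n)\le n$. Then
\[a(n)\le\frac{C_0}K\,\alpha\Bigl(\frac n{100K}\Bigr).\]
\end{prop}

\begin{proof}
Put
\begin{gather*}
\ell:=\frac n{100K},\qquad\mu:=5\alpha(\ell),\qquad\Lambda:=K^{100}\beta(n),\qquad A_1:=\frac{\Lambda Kn}\mu,\\
\Xi:=K^{20}\Lambda,\qquad B:=\Lambda/K,\qquad J:=K^{44},
\end{gather*}
and let $N$ be a power of $2$ in $[100nJ,200nJ]$. For $K_0$ large, (\ref{crosspar}) holds and $\ell\ge10\,\Xi$. By (\ref{beta}), $\log N\le E\le CK^{45}\beta(n)$. Hence every term $CE$ or $C(N/n)E$ that occurs below is at most $\Lambda$.

Define
\[\kappa(A):=\exp\bigl(-\Lambda(A/A_1)^{5/4}-\Lambda(A_1/A)^{5/4}\bigr),\qquad g(v):=\sum_w\kappa(A)f(v,w).\]
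Here and below the sum is over all $w\in\cL/\Z v$ with $A=\det(w,v)>0$. The function $g$ does not depend on a frame. We shall bound it from above by analytic continuation, and from below by Lemma \ref{lower}.

\emph{Step 1: freezing the coefficients.} Consider any frame, and choose $x_0\in2d\Z\cap[8\ell,9\ell]$. Let $\Omega$ be the set of $z=(z_1,z_2)\in\C^2$, in the coordinates of this frame, such that
\[\frac n5<|z_i|<2Kn,\qquad\Re z_i>x_0,\qquad|\arg z_1z_2|<0.35\pi,\qquad\sum_{i=1}^2|\arg(z_i-x_0)|<\frac\pi2 .\]
For $z\in\Omega$ put $Q=Q(z):=Kn(1/|z_1|+1/|z_2|)$, so that $1\le Q\le10K$. Put also
\[\kappa_z(\lambda):=\kappa(z_1z_2\lambda)\,e^{\mu(z_1+z_2)\lambda}.\]
Let $|\arg\lambda|\le0.01\pi$ and $r:=|z_1z_2\lambda|/A_1$. Since $\cos0.45\pi>1/7$,
\begin{equation}\label{kappa}
\log|\kappa_z(\lambda)|\le\Lambda\Bigl(Qr-\frac{r^{5/4}+r^{-5/4}}7\Bigr)\le C_1\Lambda Q^5 .
\end{equation}
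For $v=(x,y)\in2d\Z^2$ with $x_0\le x,y\le N/10$, define
\[g_z(v):=\sum_w\kappa_z(\lambda)\,e^{-\mu(x+y)\lambda}f(v,w),\qquad\lambda:=\frac A{xy}=\frac Lx-\frac by .\]
Then $g_v(v)=g(v)$ whenever $v\in\Omega$. The estimates of Step 2 show that the series converges uniformly, so $g_z(v)$ is holomorphic in $z$. The reflection $v\mapsto\bar v$ in the line $x=y$ maps $O(v,w)$ to $O(\bar v,-\bar w)$. Hence $g_z(x,y)=g_z(y,x)$.

\emph{Step 2: analyticity in one coordinate.} Fix $z$ and $x$. We claim that
\begin{equation}\label{norm}
e^{-(C_1+1)\Lambda Q^5}g_z(x,y)
\end{equation}
is within $e^{-4\Xi}$ of a function of $y$ that is continuous and bounded by $1$ on $\{\Re y\ge x_0,\ |y|\le N/10\}$ and holomorphic in the interior.

The terms with $L<100x$ have $0<\lambda<100$. For them $r\le400K^2n^2/A_1\le CK^{-98}$, by (\ref{beta}). There are at most $CN^2$ such terms. By (\ref{kappa}) and Lemma \ref{upper} their total is at most $e^{-5\Xi}$ in modulus, and we discard them.

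Now fix $L\ge100x$. By (\ref{tri}) the summand is
\[F_y(b):=\kappa_z(\lambda)\,e^{-\mu(x+y)\lambda}f_{x,L}(b,\,y-b,\,Y-y),\qquad\lambda=L/x-b/y .\]
Let $y$ be complex in the above range, and let $b$ be complex with $|b|\le2|y|$. Then $|\arg\lambda|\le0.01\pi$ and $\Re\bigl((x+y)\lambda\bigr)\ge L-N$. So wherever Lemma \ref{upper} applies,
\begin{equation}\label{Fbound}
\log|F_y(b)|\le C_1\Lambda Q^5-L\alpha(\ell)+CE .
\end{equation}

The summation variable $b\in[0,y)$ runs over at most two residue classes modulo $2d$, which do not depend on $y$. Fix one of them. Choose $p,p'\in[3\ell,4\ell]$ such that $p$ and $-p'$ lie midway between consecutive members of the class. We split the sum into three parts.

The terms with $b<p$ are $F_y(b)$ for a fixed set of real numbers $b$. The terms with $b>y-p'$ are $F_y(y-b')$ for a fixed set of real numbers $b'<p'$. To the remaining terms we apply (\ref{AP}), rescaled by $2d$, on the rectangle $[p,y-p']+i[-\ell,\ell]$. This replaces them by an integral of $F_y$ over the segment from $p$ to $y-p'$, together with integrals of $F_y(p+it)$ and $F_y(y-p'+it)$ over $|t|\le\ell$ against fixed bounded weights. The error is $O(Ne^{-\ell})$ times the bound for $|F_y|$ in (\ref{Fbound}).

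Each of these expressions is holomorphic in $y$, and involves only points where $|b|\le2|y|$ and Lemma \ref{upper} applies. Sum over $L$, using $\sum_Le^{-L\alpha(\ell)}\le1+\ell$. This proves the claim.

\emph{Step 3: joint analyticity.} By the claim and the symmetry of $g_z$, the function (\ref{norm}) has tame rows and columns in the variables $(x-x_0)/2d$ and $(y-x_0)/2d$. Let $\tilde g_z$ be the extension of $g_z$ given by Lemma \ref{cross}, and put
\[G(z):=\tilde g_z(z).\]
The extension is a fixed linear operation, so $G$ is holomorphic on $\Omega$. There the factors $1/\omega$ have modulus at most $\exp(CB\sqrt K)\le e^\Lambda$. Hence
\begin{equation}\label{G}
|G(z)|\le e^{C_2\Lambda Q^5}\quad(z\in\Omega),\qquad|G(v)-g(v)|\le e^{C_2\Lambda Q^5-\Xi}\quad(v\in\Omega\cap2\cL).
\end{equation}
In particular $|G|\le e^{K^6\Lambda}$ on $\Omega$.

For $j\in\Z/8\Z$, let $G_j$ and $\Omega_j$ belong to the frame rotated through $j\pi/4$. In standard coordinates put $v(\zeta):=n(\cos\zeta,\sin\zeta)$. We assert that $v(\zeta)\in\Omega_j$ whenever
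\begin{equation}\label{strip}
|\Re\zeta-(j+1)\pi/4|\le\pi/6,\qquad|\Im\zeta|\le1+\log K .
\end{equation}
To check this, write $\zeta-j\pi/4=s+it$, so that $z_1=n\cos(s+it)$ and $z_2=n\sin(s+it)$. Then $n/4\le\Re z_i\le|z_i|\le1.5Kn$ and $|\arg z_1z_2|\le\pi/3$. Moreover
\[\Re z_1\Re z_2-|\Im z_1\Im z_2|=n^2\sin s\cos s\ge n^2/4 .\]
Replacing $z_i$ by $z_i-x_0$ lowers the left side by at most $x_0\sqrt2\,n\cosh t<n^2/5$. So it stays positive, which is the last condition in the definition of $\Omega$.

When $|\Im\zeta|=\log K$ we have $|z_i|\ge Kn/3$, and so $Q\le6$. Therefore
\begin{equation}\label{boost}
|G_j(v(\zeta))|\le e^{C_3\Lambda}\qquad\text{if (\ref{strip}) holds and }|\Im\zeta|=\log K .
\end{equation}

\emph{Step 4: adjacent frames agree.} Let $D:=G_j-G_{j+1}$. The two rectangles (\ref{strip}) overlap in $|\Re\zeta-\zeta_j|\le\pi/24$, where $\zeta_j:=(2j+3)\pi/8$. For real $\zeta$ in the overlap, the polydisc of radius $n/100$ about $v(\zeta)$ lies in $\Omega_j\cap\Omega_{j+1}$. On it $|D|\le M:=2e^{K^6\Lambda}$. At its points in $2\cL=4\Z^2$ we have $|D|\le Me^{-\Xi}$, since both $G_j$ and $G_{j+1}$ approximate $g$ there.

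Interpolate $D$ in each standard coordinate at $k=\lfloor\Xi/10\rfloor$ consecutive multiples of $4$ surrounding the center. The Lebesgue constant is at most $2^k$. By Hermite's formula the remainder in one variable is at most $2M(800k/n)^k$. Hence, for real $\zeta$ in the overlap,
\[|D(v(\zeta))|\le4^kMe^{-\Xi}+2^{k+2}M(800k/n)^k\le e^{-\Xi/2}.\]

On the upper and on the lower half of the overlap, the maximum principle for the subharmonic function $\log|D(v(\zeta))|$ now gives
\[\log|D(v(\zeta_j+s+it))|\le\log M-\frac\Xi2\,\cos(12s)\,\frac{\sinh12(1+\log K-|t|)}{\sinh12(1+\log K)} .\]
For $s=0$ and $|t|\le\log K$, the right side is at most $2K^6\Lambda-K^8\Lambda/4$. Thus
\begin{equation}\label{glue}
|D(v(\zeta_j+it))|\le1\qquad(|t|\le\log K).
\end{equation}

\emph{Step 5: the maximum principle.} Let $v_0=(0,n)$ in the frame of the statement. Then $v_0\in2\cL$, and $v_0=v(\zeta^*)$ for a multiple $\zeta^*$ of $\pi/4$. Integrate
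\[\frac1{4\pi i}\,G_j(v(\zeta))\cot\frac{\zeta-\zeta^*}2\]
around the rectangle $\zeta_{j-1}\le\Re\zeta\le\zeta_j$, $|\Im\zeta|\le\log K$, and sum over the eight values of $j$. The only pole is $\zeta^*$, the center of one rectangle. By (\ref{G}) the sum is therefore within $1$ of $g(v_0)$. The vertical sides cancel up to $O(\log K)$ by (\ref{glue}), and the horizontal sides are bounded by (\ref{boost}). Hence
\[\log g(v_0)\le(C_3+1)\Lambda .\]

On the other hand, all the terms of $g(v_0)$ are nonnegative. Take the term $w=(L,0)$ with $L\in2d\N$ and $A_1\le Ln\le2A_1$. Then $\kappa(Ln)\ge e^{-4\Lambda}$, and Lemma \ref{lower} gives
\[\log g(v_0)\ge2a(n)A_1/n-5\Lambda=2\Lambda Ka(n)/\mu-5\Lambda .\]
Comparing the two bounds proves the proposition.
\end{proof}

\begin{theo}\label{rate}
There is an absolute constant $\gamma$ such that $t\alpha(t)\le C(\log t)^\gamma$ for all $t\ge2$. Consequently, for every symmetric nonnegative $\Delta\ne0$ of order $q$ and every even $m\ge2$,
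\[h-C\frac{(\log m)^\gamma}{m^2}\le\frac{\log\theta(m+2)-\log\theta(m)}2\le h\le\frac{\log\theta(m)}m\le h+C\frac{(\log m)^\gamma}{m^2},\]
where $C$ depends only on $q$.
\end{theo}

\begin{proof}
Put $c(t):=t\alpha(t)$, and note that $c(t)\ge1/2$ for $t\ge1$. In each frame apply Proposition \ref{main} with some $n\in[t/2,t]$, and with $K/200$ in place of $K$. By monotonicity we obtain an absolute constant $C_4>1$ such that
\begin{equation}\label{cthm}
c(t)\le C_4\,c(t/K)\qquad\text{whenever }K\ge200K_0\text{ and }K^{200}\beta(t)\le t .
\end{equation}

First take $K=\max(200K_0,C_4^2)$. By Proposition \ref{zero}, (\ref{cthm}) applies for all $t\ge t_0(q)$, and it gives $c(t)/\sqrt t\le c(t/K)/\sqrt{t/K}$. Hence $c(t)\le C\sqrt t$, and so $\beta(t)\le C\sqrt t$.

We may therefore take $K=t^{1/500}$ in (\ref{cthm}) for all $t\ge t_1(q)$. This gives $c(t)\le C_4\,c(t^{499/500})$. Iteration yields $c(t)\le C(\log t)^\gamma$ with $\gamma=\log C_4/\log(500/499)$.

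The errors of the upper and lower bounds are $a(m)/m$ and $(a(m)-a(m+2))/2$. Both are nonnegative by Lemma \ref{basic}. For $m\ge4$, convexity bounds the second by $a(m')/(m-m')$, where $m'=2\lfloor m/4\rfloor$. The case $m=2$ is absorbed in $C$.
\end{proof}

\section{Computing the Entropy}

\begin{theo}\label{alg}
For each $q$ there is a deterministic algorithm with the following property. Given a symmetric nonnegative matrix $\Delta$ of order $q$, scaled to have largest entry $1$, and given $0<\epsilon<1/2$, it computes $h(\Delta)$ within $\epsilon$ in time $\exp\bigl(C(\log1/\epsilon)^{\gamma+3}\bigr)$. It reads $C(\log1/\epsilon)^{\gamma+3}$ digits of each entry.
\end{theo}

\begin{proof}
Encode a coloring of a side of length $k$ by listing, for each of its $k$ edges, the ordered pair of end colors. Then the function $Z_P$ of the $k\times k$ axis square becomes a tensor $X_k$ with four legs, each in $V^{\otimes k}$, where $V=\R^{q^2}$. Entries with inconsistent indices are zero. The tensor $X_{2k}$ is the contraction of a $2\times2$ array of copies of $X_k$.

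The algorithm has two parameters, an integer $\chi$ and a power $n$ of $2$. For $k=1,2,4,\ldots,n$ it holds a tensor $\tilde X_k$ whose legs lie in a subspace $V_k\subseteq V^{\otimes k}$ of dimension at most $4\chi$. Only the coordinates of $\tilde X_k$ in an orthonormal basis of $V_k$ are stored.

Start with $\tilde X_1=X_1$. Given $\tilde X_k$, contract four copies to a tensor $X'$ with legs in $V_k\otimes V_k$. For each leg, view $X'$ as a matrix from that leg to the other three, and take its $\chi$ leading singular vectors on that leg. Let $V_{2k}$ be the span of all these vectors. Obtain $\tilde X_{2k}$ by projecting the four legs of $X'$ orthogonally onto $V_{2k}$. Each step takes $\chi^{O(1)}$ operations. The output is $n^{-2}\log\|\tilde X_n\|_2$.

The algorithm commutes with rescaling of $\Delta$, so in the analysis we may assume $h=0$. By Theorem \ref{rate}, $\beta(n)\le C(\log n)^{\gamma+2}$. For $k\ge2$, the two diagonals cut the square into four dyadic triangles. By Lemma \ref{norms}(c), the product of their norms is at most
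\[M:=\exp\bigl(C(\log n)^{\gamma+2}\bigr).\]
Thus $\|X_k\|_2\le M$ for all $k\le n$.

Now view $X_k$ as a matrix from one leg to the other three. It factors through the colorings of the two half-diagonals that bound the triangle on that leg. The Hilbert--Schmidt norms of the two factors have product at most $M$. Hence the singular values of this matrix sum to at most $M$. So it is within $M/\sqrt\chi$, in Hilbert--Schmidt norm, of a matrix of rank $\chi$.

Put $\delta_k:=\|\tilde X_k-X_k\|_2$, and suppose that $\delta_k\le M$. By (\ref{CS}), $\delta':=\|X'-X_{2k}\|_2\le32M^3\delta_k$. Projecting one leg changes $X'$ by at most its distance from rank $\chi$, which is at most $\delta'+M/\sqrt\chi$. Therefore
\begin{equation}\label{rec}
\delta_{2k}\le160M^3\delta_k+4M/\sqrt\chi .
\end{equation}
It follows that $\delta_k\le(200M^3)^{\log_2k}/\sqrt\chi$. This is at most $1/4$ for all $k\le n$ if $\chi=\lceil\exp(C(\log n)^{\gamma+3})\rceil$ with $C$ large enough.

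Exact arithmetic is not needed. The analysis uses only that the chosen subspaces are nearly optimal. An additional error of $\chi^{-1}\|X'\|_2$ in each step changes only the constants in (\ref{rec}), and this accuracy is attained with $\chi^{O(1)}$ bit operations. Rounding the entries of $\Delta$ to within $\chi^{-2}$ gives $\delta_1\le C/\chi$, which is equally harmless. So we may assume $\delta_n\le1/2$.

By (\ref{geone}) we then have $1/2\le\|\tilde X_n\|_2\le2M$. The output is thus within $n^{-2}\log2M$ of $h$. This is less than $\epsilon$ for some power of two $n\le C/\epsilon$.
\end{proof}

For example, the hard-core model with activity $\lambda$ corresponds to $\Delta_{11}=1$, $\Delta_{12}=\Delta_{21}=\lambda^{1/4}$ and $\Delta_{22}=0$. Theorems \ref{rate} and \ref{alg} apply to it with the same constants for all $\lambda>0$. This includes the range around its phase transition, which is left open in \cite{ABMP}. We expect that the logarithm in Theorem \ref{rate} can be removed and that $h$ is always computable in time polynomial in $1/\epsilon$, but we have not proved either statement.

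\end{document}
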